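\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Span}{Span}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Oc}{\mathcal O}
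\newcommand{\Uc}{\mathcal U}
\newcommand{\mf}{\mathfrak}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Rank rigidity for spacelike submanifolds]{Higher rank rigidity for closed spacelike submanifolds of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a rank rigidity theorem for discrete groups acting co-compactly on a spacelike submanifold of maximal dimension in a reductive homogeneous space. This class contains the holonomy groups of closed convex real projective manifolds, and the spacelike co-compact groups of pseudo-hyperbolic geometry.
\end{abstract}

\maketitle

\section{Introduction}

Let $H\leq G\leq \GL_d(\Rb)$ be reductive groups. More precisely, assume that each has finite index in the real points of an algebraic group and is closed under transposition. Assume also that $\mf h$ contains no non-zero ideal of $\mf g$. The form $\tr(YZ)$ on $\mf g$ induces a $G$-invariant pseudo-Riemannian metric on $G/H$. We write $p$ for its number of positive directions and assume that $p\geq 1$. A smooth submanifold of $G/H$ is \emph{spacelike} if its induced metric is Riemannian.

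\begin{definition}
A discrete subgroup $\Gamma\leq G$ is \emph{spacelike co-compact in $G/H$} if it acts properly discontinuously and co-compactly on a connected $p$-dimensional spacelike submanifold $M\subset G/H$.
\end{definition}

The name is taken from Beyrer--Kassel~\cite{BK}, who work in pseudo-hyperbolic space. Here are three families of examples.

\begin{enumerate}
\item \emph{Locally symmetric spaces.} If $H$ is a maximal compact subgroup, the spacelike co-compact groups are the co-compact lattices in $G$.

\item \emph{Convex real projective manifolds.} Let $G=\SL_d(\Rb)$, and let $G/H$ be the space of pairs consisting of a line and a complementary hyperplane, so that $p=d-1$. Suppose that $\Gamma$ divides a properly convex domain $\Omega\subset\Pb(\Rb^d)$. Let $\varphi$ be the characteristic function of a cone over $\Omega$. The Hessian of $\log\varphi$ is positive definite, so the pairs $(\Rb v,\ker d\varphi_v)$ form a spacelike copy of $\Omega$.

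\item \emph{Pseudo-hyperbolic geometry.} Let
\[
G/H=\OO(p,q+1)/\OO(p,q)=\Hb^{p,q}=\{v\in\Rb^{p,q+1}:\ip{v,v}=-1\}.
\]
Consider hyperbolic groups with boundary a $(p-1)$-sphere which are $\Hb^{p,q}$-convex co-compact in the sense of~\cite{DGK}. Up to the choice of a lift to this quadric, they are spacelike co-compact~\cite{SST}. Such representations fill entire connected components of representation varieties~\cite{BK}, and the groups need not be isomorphic to lattices~\cite{MST}.
\end{enumerate}

The rank rigidity theorem of Ballmann~\cite{Bal} and Burns--Spatzier~\cite{BS} sorts closed non-positively curved manifolds into three kinds: rank one, locally a product, and locally symmetric of higher rank. Cavallucci--Lytchak--Stadler~\cite{CLS} have recently extended it to geometric actions on CAT(0) spaces. Zimmer~\cite{Zim} proved a version for closed convex real projective manifolds, where there is no curvature hypothesis to work with.

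The purpose of this paper is to prove rank rigidity for all spacelike co-compact groups. We assume nothing about the curvature of $M$ or the Zariski closure of $\Gamma$. Rank one behavior is expressed by the following standard notion.

\begin{definition}
An element $\gamma$ of a finitely generated group is \emph{Morse} if $n\mapsto\gamma^n$ is a quasi-geodesic, and every quasi-geodesic with endpoints on $\gamma^{\Zb}$ stays within a distance of $\gamma^{\Zb}$ that depends only on its quasi-geodesic constants.
\end{definition}

\begin{theorem}[see Section~\ref{sec:main}]\label{thm:main}
Suppose that $\Gamma\leq G$ is spacelike co-compact in $G/H$. Then the Zariski closure of $\Gamma$ is reductive, and a finite index subgroup of $\Gamma$ is isomorphic to
\[
\Zb^k\times\Gamma_0\times\Gamma_1\times\dots\times\Gamma_r \qquad (k,r\geq 0),
\]
where:
\begin{enumerate}
\item $\Gamma_0$ is a co-compact lattice in a (possibly trivial) connected semisimple Lie group with trivial center and no compact factors,
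\item each of $\Gamma_1,\dots,\Gamma_r$ contains a Morse element and is not virtually cyclic, and
\item if $r=0$, then $\Gamma$ is a co-compact lattice in its Zariski closure.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:trichotomy}
If $\Gamma\leq G$ is spacelike co-compact in $G/H$, then one of the following holds:
\begin{enumerate}
\item $\Gamma$ contains a Morse element,
\item $\Gamma$ is virtually a direct product of two infinite groups, or
\item the Zariski closure of $\Gamma$ is, up to a compact factor, semisimple of real rank at least two, and $\Gamma$ is an irreducible co-compact lattice in it.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:dense}
If $\mf g$ is simple and $H$ is non-compact, then every Zariski dense spacelike co-compact subgroup of $G$ contains a Morse element.
\end{corollary}

By Benoist~\cite{Ben03}, a group dividing an irreducible non-symmetric domain is Zariski dense. A Morse geodesic cannot lie in a properly embedded simplex of dimension at least two. So Corollary~\ref{cor:dense}, applied to the second family above, recovers Zimmer's theorem that an irreducible divisible domain of higher rank is symmetric.

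In pseudo-hyperbolic space we can say more: higher rank is visible on the boundary, and it forces a symmetric submanifold. For $M\subset\Hb^{p,q}$, let $\partial M$ be the set of null rays that are limits of rays through points of $M$.

\begin{definition}\
\begin{itemize}
\item Two points of $\partial M$ are \emph{joined by a photon segment} if they are orthogonal. The segment between them then lies in $\partial M$, by Lemma~\ref{lem:cone}.
\item An element $\gamma\in\Gamma$ has \emph{rank one} if $\gamma$ and $\gamma^{-1}$ are proximal on $\Rb^{p,q+1}$, and each of their attracting lines contains a point of $\partial M$ that is orthogonal to no other point of $\partial M$.
\item $M$ is \emph{extrinsically symmetric} if, for every $m\in M$, it is preserved by the linear map equal to $-1$ on $T_mM$ and to $+1$ on $(T_mM)^\perp$. In particular $M$ is then a Riemannian symmetric space.
\end{itemize}
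\end{definition}

\begin{theorem}[see Section~\ref{sec:hpq}]\label{thm:hpq}
Suppose that $p\geq 2$ and that a discrete group $\Gamma\leq\OO(p,q+1)$ acts properly discontinuously and co-compactly on a connected spacelike $p$-manifold $M\subset\Hb^{p,q}$. If $\Gamma$ is not virtually a direct product of two infinite groups, then the following are equivalent:
\begin{enumerate}
\item a finite index subgroup of $\Gamma$ acts properly discontinuously and co-compactly on a connected extrinsically symmetric spacelike $p$-manifold $M'$ of rank at least two, with $\partial M'=\partial M$,
\item any two points of $\partial M$ are joined by a chain of at most four photon segments,
\item any two points of $\partial M$ are joined by a finite chain of photon segments,
\item $\Gamma$ contains no rank one element,
\item $\Gamma$ is not acylindrically hyperbolic, and
\item $\Gamma$ contains no Morse element.
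\end{enumerate}
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item Every irreducible Hermitian symmetric space $L/K_L$ of non-compact type and higher rank occurs as $M'$. Take the adjoint orbit of a suitably scaled generator of the center of $\mf k_L$, with the Killing form.
\item Moriani--Rungi--Trebeschi~\cite{MRT} show that a complete maximal spacelike $p$-manifold in $\Hb^{p,q}$ is the product of a Euclidean space and a Ricci-negative manifold. That splitting does not separate rank one from higher rank. We do not use maximal submanifolds.
\item For general $G/H$ we obtain Morse elements only. We do not prove that the factors $\Gamma_1,\dots,\Gamma_r$ are acylindrically hyperbolic.
\end{enumerate}
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
Let $X$ be the Riemannian symmetric space of $G$. Each $m\in G/H$ determines a totally geodesic copy $X_m\subset X$ of the symmetric space of $H$. As $m$ ranges over $M$, these subspaces are the fibers of a $1$-Lipschitz map $X\to M$. The main geometric step is the following.

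\begin{theorem}[see Section~\ref{sec:avoid}]\label{thm:avoid}
If $Y\subset\partial X$ is a minimal non-empty closed $\Gamma$-invariant set, then $Y\cap\partial X_m=\emptyset$ for every $m\in M$.
\end{theorem}

This is proved by a degree argument, and it takes the place of convexity. It implies that the Zariski closure of $\Gamma$ is reductive and that $\Gamma$ is co-compact in the stabilizer of its limit set $\Lambda$. So $\Gamma$ virtually splits whenever $\Lambda$ does, and $\Gamma$ is a lattice whenever $\Lambda$ is the whole flag manifold.

For each remaining factor we find a loxodromic element with virtually cyclic centralizer. If there were none, $\Lambda$ would be closed under certain projections in the Tits building. Composing four projections gives symmetries of a residue that are arbitrarily close to the identity, and Zariski density forces $\Lambda$ to be full or to split. This adapts the central idea of~\cite{Zim}, where a boundary face is shown to have a non-discrete Zariski dense automorphism group. Holonomy between opposite residues is also used by Kleiner--Leeb~\cite{KL} to study invariant convex sets; see also Quint~\cite{Qui}.

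Finally, a second use of Theorem~\ref{thm:avoid} shows that such an element is Morse.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects background. Sections~\ref{sec:fibration} and~\ref{sec:avoid} construct the fibration and prove Theorem~\ref{thm:avoid}. The product decomposition is obtained in Section~\ref{sec:split}. Section~\ref{sec:centralizers} concerns arbitrary discrete Zariski dense groups. Theorems~\ref{thm:main} and~\ref{thm:hpq} are proved in Sections~\ref{sec:main} and~\ref{sec:hpq}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{sec:notation}
Let $K=G\cap\OO(d)$. Write $\mf g=\mf k\oplus\mf p$ for the decomposition into antisymmetric and symmetric matrices, and $\mf q$ for the orthogonal complement of $\mf h$ under the trace form. Then $p=\dim(\mf p\cap\mf q)$.

The trace form on $\mf p$ makes $X=G/K$ a non-positively curved symmetric space, with base point $o$ and visual boundary $\partial X$. For $m=gH$ put $X_m=gH\cdot o$. This is a connected complete totally geodesic submanifold of codimension $p$.

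For a unit vector $Z\in\mf p$, let $\xi_Z=\lim_{t\to\infty}\exp(tZ)o$. The Lie algebra of the stabilizer of $\xi_Z$ is the sum $\mf g_{\geq0}$ of the eigenspaces of $\ad Z$ with non-negative eigenvalue. Each $G$-orbit in $\partial X$ is a $K$-orbit, and so is compact. It meets $\partial X_H$ in finitely many $H$-orbits, because a maximal Abelian subspace of $\mf p\cap\mf h$ contains only finitely many matrices with a given characteristic polynomial.

\subsection{Flags and limit sets}
Suppose that $L$ is the identity component of a real algebraic group closed under transposition, and let $X_L$ be its symmetric space. Fix the usual data:
\begin{itemize}
\item a Cartan subspace $\mf a$, with $A=\exp\mf a$ and closed Weyl chamber $\mf a^+$,
\item the simple restricted roots $\Delta$, and the Weyl group $W$ with longest element $w_0$,
\item the centralizer $C_A$ of $A$, which is the product of $A$ and a compact group, and
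\item the opposite minimal parabolic subgroups $P=C_AN^+$ and $P^-=C_AN^-$.
\end{itemize}

Let $\Fc=L/P$. We identify the space $\Fc^{(2)}$ of pairs of opposite flags with $L/C_A$ by $gC_A\mapsto(gP,gw_0P)$. The group $W$ acts on it from the right. For a flag $x=gP$ and a subset $\Lambda\subset\Fc$, put
\[
c(x)=\{g\xi_Z: Z\in\mf a^+,\ |Z|=1\}\subset\partial X_L,\qquad |\Lambda|=\bigcup_{x\in\Lambda}c(x).
\]
If $\Lambda$ is closed, then so is $|\Lambda|$.

An element $\gamma\in L$ is \emph{loxodromic} if $\gamma=g\,k\exp(Z)\,g^{-1}$, with $Z$ in the interior of $\mf a^+$ and $k$ in the compact part of $C_A$. Its attracting and repelling flags are $(\gamma^+,\gamma^-)=gC_A$.

\begin{theorem}[Benoist~\cite{Ben97}]\label{thm:benoist}
A Zariski dense subgroup $\Gamma\leq L$ has a unique minimal non-empty closed invariant set $\Lambda\subset\Fc$, called its limit set. The pairs $(\gamma^+,\gamma^-)$, for $\gamma\in\Gamma$ loxodromic, form a dense subset of $\Lambda\times\Lambda$.
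\end{theorem}

Passing to a finite index subgroup does not change $\Lambda$. Every non-empty open subset of $\Lambda$ is Zariski dense in $\Fc$, since finitely many of its translates cover $\Lambda$. In particular, the points of $\Lambda$ opposite to a given flag are dense in $\Lambda$.

\begin{observation}\label{obs:flags}
Let $\Lambda$ be the limit set of a Zariski dense subgroup of $L$.
\begin{enumerate}[(a)]
\item If $g_n\in L$ preserve $\Lambda$ and $g_no\to\xi\in\partial X_L$, then $\xi\in|\Lambda|$.
\item Let $\gamma\in L$ be loxodromic with $(\gamma^+,\gamma^-)=gC_A$, and let $F=gA\cdot o$. For every $\xi\in\partial X_L$, the sequence $\gamma^n\xi$ converges to a point of $\partial F$.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), use the Cartan decomposition $g_n=k_n\exp(Z_n)l_n$. We may assume that $k_n\to k$, $l_n\to l$ and $Z_n/|Z_n|\to Z$, so that $\xi=k\xi_Z$. Choose $hP\in\Lambda$ with $lh\in N^-P$. Every root that is positive on $Z$ tends to infinity on $Z_n$. Hence $g_nh\xi_Z\to k\xi_Z$, and each $g_nh\xi_Z$ lies in $|\Lambda|$.

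For (b), assume that $g=1$. The Bruhat decomposition gives $\xi=u\eta$ with $u\in N^-$ and $\eta\in\partial F$. Then $\gamma^n\xi=\gamma^nu\gamma^{-n}\eta\to\eta$.
\end{proof}

\subsection{Morse elements}
A quasi-geodesic is Morse exactly when its divergence is completely superlinear. We use this in the following form.

\begin{theorem}[Arzhantseva--Cashen--Gruber--Hume~\cite{ACGH}]\label{thm:detour}
Suppose that $n\mapsto\gamma^n$ is a quasi-geodesic in a finitely generated group and that $\gamma$ is not Morse. Then there is $C\geq1$ such that, for infinitely many $n\geq1$, some path of length at most $Cn$ in the Cayley graph joins $\gamma^{-n}$ to $\gamma^n$ outside the ball of radius $n/C$ about the identity.
\end{theorem}

\section{A fibration of the symmetric space}\label{sec:fibration}

In Sections~\ref{sec:fibration}--\ref{sec:split}, $\Gamma$ is spacelike co-compact in $G/H$ and $M$ is as in the definition. Then $M$ is complete, and $\Gamma$ is finitely generated and quasi-isometric to $M$. By Selberg's lemma we may assume that $\Gamma$ is torsion-free. This is harmless for Theorem~\ref{thm:avoid}, since a minimal set for a group is a union of minimal sets for any finite index normal subgroup.

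\begin{proposition}\label{prop:fibration}
Every $x\in X$ lies in $X_m$ for exactly one point $m=\pi(x)$ of $M$. The map $\pi:X\to M$ is a $\Gamma$-equivariant $1$-Lipschitz fiber bundle.
\end{proposition}

\begin{proof}
The set $\{(x,m):x\in X_m\}\subset X\times G/H$ is the closed orbit $G\cdot(o,H)$. It fibers over $G/H$ with fiber $X_H$. Its restriction $E$ to $M$ is therefore a connected closed submanifold of $X\times M$, of dimension $\dim X$.

Decompose $Y\in\mf g$ according to
\[
\mf g=(\mf k\cap\mf h)\oplus(\mf k\cap\mf q)\oplus(\mf p\cap\mf h)\oplus(\mf p\cap\mf q).
\]
The trace form is negative on $\mf k$ and positive on $\mf p$, so $\tr(Y_{\mf q}^2)\leq\tr(Y_{\mf p}^2)$. By homogeneity, $|\dot m|\leq|\dot x|$ for every tangent vector $(\dot x,\dot m)$ of $E$.

Thus $E\to X$ is a local diffeomorphism, and the metric pulled back from $X$ is bi-Lipschitz to the complete metric induced by $X\times M$. So $E\to X$ is a covering. It is a diffeomorphism because $X$ is simply connected. The same inequality shows that $\pi$ is $1$-Lipschitz.
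\end{proof}

The fibers are contractible. Hence $M$ is contractible, and the bundle $\Gamma\backslash X\to\Gamma\backslash M$ has a continuous section. Fix one, and lift it to an equivariant section $\sigma:M\to X$. Define
\[
\Oc=\bigcup_{m\in M}\partial X_m\subset\partial X .
\]

\begin{observation}\label{obs:bounded}
If $x_n\to\xi\in\partial X$ and $\pi(x_n)$ is bounded, then $\xi\in\Oc$.
\end{observation}

\begin{proof}
Along a subsequence, $\pi(x_n)=g_nm$ with $m\in M$ and $g_n\to1$ in $G$. The points $g_n^{-1}x_n$ lie in $X_m$ and converge to $\xi$.
\end{proof}

\begin{lemma}\label{lem:centralizer}
Let $\Phi\subset\Gamma$ be finite, with centralizer $C_\Gamma(\Phi)$, and let $R>0$. There is a compact set $D\subset M$ such that $\pi(x)\in C_\Gamma(\Phi)\cdot D$ whenever $d(x,\gamma x)\leq R$ for all $\gamma\in\Phi$.
\end{lemma}

\begin{proof}
Write $\pi(x)=\delta m$, with $\delta\in\Gamma$ and $m$ in a fixed compact set. Each $\delta^{-1}\gamma\delta$ moves $m$ by at most $R$. So the tuple $(\delta^{-1}\gamma\delta)_{\gamma\in\Phi}$ takes finitely many values, and its value determines the coset $C_\Gamma(\Phi)\delta$.
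\end{proof}

\section{Minimal sets avoid the fibers}\label{sec:avoid}

\begin{lemma}\label{lem:transverse}
Let $\xi\in\partial X$.
\begin{enumerate}[(a)]
\item If $\xi\in\Oc$, then there is a compact set $D\subset M$ such that $\bigcup_{m\in D}\partial X_m$ contains a neighborhood of $\xi$ in $G\cdot\xi$.
\item There is $m\in M$ with $\xi\notin\partial X_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $m\in M$ and $\xi\in\partial X_m$. Let $G_\xi$ be the stabilizer of $\xi$. We claim that the orbit $G_\xi\cdot m$ has positive codimension in $G/H$ and is transverse to $M$ at $m$.

After translating by an element of $G$, we may assume that $m=H$ and $\xi=\xi_Z$ with $Z\in\mf p\cap\mf h$. Then $\ad Z$ preserves $\mf h$ and $\mf q$. Write $\mf q=\mf q_{<0}\oplus\mf q_0\oplus\mf q_{>0}$ according to the sign of its eigenvalues. The tangent space of the orbit is $\mf q_{\geq0}$. Its orthogonal complement is $\mf q_{>0}$, which is totally isotropic.

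The space $T=T_mM$ is a positive definite subspace of $\mf q$ of maximal dimension, so $T^\perp$ is negative definite. Hence $T^\perp\cap\mf q_{>0}=0$, which means that
\begin{equation}\label{eq:transverse}
T+\mf q_{\geq0}=\mf q .
\end{equation}
If $\mf q_{\geq 0}=\mf q$, then $\mf q_{>0}=0$ and so $[Z,\mf q]=0$. This is impossible, since $\{Y\in\mf h:[Y,\mf q]=0\}$ is an ideal of $\mf g$. The claim follows.

For (a), the manifold $\{g\in G:gH\in M\}$ has tangent space $T\oplus\mf h$ at the identity. By~\eqref{eq:transverse}, the map $g\mapsto g\xi$ from this manifold to $G\cdot\xi$ is a submersion there. Moreover $g\xi\in\partial X_{gH}$.

For (b), the set $\{gH:g^{-1}\xi\in\partial X_H\}$ is a finite union of $G_\xi$-orbits, by Section~\ref{sec:notation}. By the claim, it meets $M$ in a set of measure zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
Suppose for a contradiction that $Y$ meets $\Oc$. Since $Y$ is minimal, it lies in one $G$-orbit. By Lemma~\ref{lem:transverse}(a), the invariant set $Y\cap\Oc$ is open in $Y$, and so it equals $Y$. By the same lemma and compactness, there is a compact set $D\subset M$ with
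\[
Y\subset\bigcup_{m\in D}\partial X_m .
\]
Enlarge $D$ so that $\Gamma D=M$, and let $R$ be the diameter of $\sigma(D)$. The inclusion also holds for each translate $\gamma D$. Fix $\xi\in Y$. Then for every $m\in M$ there is $m'\in M$ with
\[
\xi\in\partial X_{m'}\quad\text{and}\quad d(\sigma(m),\sigma(m'))\leq R .
\]

For $t\geq0$, let $\phi_t:X\to X$ move each point a distance $t$ toward $\xi$. This map is $1$-Lipschitz. Define
\[
f_t=\pi\circ\phi_t\circ\sigma:M\to M .
\]
With $m,m'$ as above, the ray from $\sigma(m')$ to $\xi$ stays in $X_{m'}$, so $f_t(m')=m'$. Therefore
\[
d(f_t(m),m)\leq d(f_t(m),f_t(m'))+d(m',m)\leq 2R
\]
for all $m\in M$ and $t\geq 0$. So $(f_s)_{0\leq s\leq t}$ is a proper homotopy from the identity to $f_t$. Thus $f_t$ has degree one and is onto.

Now let $m\in M$ be arbitrary, and choose $m_t$ with $f_t(m_t)=m$. The points $m_t$ stay within $2R$ of $m$. Hence the points $\phi_t(\sigma(m_t))\in X_m$ converge to $\xi$. We conclude that $\xi\in\partial X_m$ for every $m\in M$, which contradicts Lemma~\ref{lem:transverse}(b).
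\end{proof}

The first consequence extends Vey's semisimplicity theorem for divisible cones~\cite{Vey}; for $\Hb^{p,q}$, compare~\cite{BK}. The link between reductivity and minimal displacement is classical, see for instance~\cite{Lab}.

\begin{corollary}\label{cor:reductive}
The Zariski closure of $\Gamma$ is reductive.
\end{corollary}

\begin{proof}
Let $\Phi$ be a finite generating set, and put $e(x)=\sum_{\gamma\in\Phi}d(x,\gamma x)^2$. This function is invariant under the center of $\Gamma$. So, by Lemma~\ref{lem:centralizer}, it has a minimizing sequence $x_n$ with $\pi(x_n)$ bounded. An accumulation point of $x_n$ in $\partial X$ would be fixed by $\Gamma$ and would lie in $\Oc$. Theorem~\ref{thm:avoid} excludes this. Hence $e$ attains its minimum at some $x_0\in X$.

The nearest point projection $\GL_d(\Rb)/\OO(d)\to X$ is $G$-equivariant and $1$-Lipschitz. So $x_0$ also minimizes $e$ on this larger space. Let $U\subset\Rb^d$ be a $\Gamma$-invariant subspace, and let $U'$ be its orthogonal complement for the inner product corresponding to $x_0$. Let $a_t$ multiply $U$ by $\exp(t)$ and fix $U'$ pointwise.

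For $\gamma\in\Gamma$, the matrices $a_t^{-1}\gamma a_t$ are bounded as $t\to+\infty$. So the convex function $t\mapsto e(a_tx_0)$ is bounded on $[0,\infty)$. It is minimal at $0$, and hence constant on $[0,\infty)$. Being real analytic, it is constant on $\Rb$. Then $a_t^{-1}\gamma a_t$ is also bounded as $t\to-\infty$, so $\gamma U'=U'$. Thus $\Gamma$ acts completely reducibly on $\Rb^d$.
\end{proof}

Let $L\leq G$ be the identity component, in the Lie group topology, of the Zariski closure of $\Gamma$. Replace $\Gamma$ by $\Gamma\cap L$. By Mostow~\cite{Mos}, after conjugating in $G$ we may assume that $L$ is closed under transposition. Then $X_L=L\cdot o$ is totally geodesic in $X$. Let $\Lambda\subset\Fc=L/P$ be the limit set of $\Gamma$.

\begin{corollary}\label{cor:stabilizer}
We have $|\Lambda|\cap\Oc=\emptyset$, and $\Gamma$ is co-compact in $S=\{g\in L:g\Lambda=\Lambda\}$.
\end{corollary}

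\begin{proof}
The set $|\Lambda|$ is the union of the images of $\Lambda$ under the continuous equivariant maps $gP\mapsto g\xi_Z$, for unit vectors $Z\in\mf a^+$. Each image is minimal, so Theorem~\ref{thm:avoid} gives the first assertion.

If $\Gamma\backslash S$ were not compact, there would be $g_n\in S$ tending to infinity with $\pi(g_no)$ bounded. By Observations~\ref{obs:flags}(a) and~\ref{obs:bounded}, any accumulation point of $g_no$ would lie in $|\Lambda|\cap\Oc$.
\end{proof}

\section{The product decomposition}\label{sec:split}

Let $Q$ be the kernel of the action of $L$ on $\Fc$. Then $\overline L=L/Q$ is semisimple, with trivial center and no compact factors. The group $Q$ is the product of a compact group and a central subgroup $A_0\cong\Rb^k$. There is a continuous homomorphism $\tau:L\to A_0$ that is the identity on $A_0$.

Write $\overline L$ as a product of as many non-trivial normal subgroups $L_i$ as possible, subject to $\Lambda$ being the product of its projections $\Lambda_i$ to the flag manifolds of the $L_i$. Then $S/Q=\prod S_i$, where $S_i$ is the stabilizer of $\Lambda_i$ in $L_i$.

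Each $S_i$ is closed and Zariski dense, so its identity component is a product of simple factors of $L_i$. The flag manifold of this component splits off from $\Lambda_i$. By maximality, either $S_i=L_i$ or $S_i$ is discrete. Collect the factors of the first kind into one group $L_0$, and number the others $L_1,\dots,L_r$. Thus
\[
S/Q=L_0\times S_1\times\dots\times S_r .
\]
For $i\geq1$, the set $\Lambda_i$ is neither the whole flag manifold nor a product over a non-trivial splitting of $L_i$.

\begin{proposition}\label{prop:split}
A finite index subgroup of $\Gamma$ is a direct product $\Zb^k\times\Gamma_0\times\dots\times\Gamma_r$, where $\Zb^k$ is co-compact in $Q$. The projection to $\overline L$ maps $\Gamma_0$ isomorphically onto a co-compact lattice in $L_0$. For $i\geq1$ it maps $\Gamma_i$ isomorphically onto a finite index subgroup of $S_i$.
\end{proposition}

\begin{proof}
The map $\ker\tau\to\overline L$ is onto with compact kernel. So the image of $[\Gamma,\Gamma]$ in $\overline L$ is discrete. It is also Zariski dense. Let $\overline\Gamma$ be the image of $\Gamma$. The identity component of the closure of $\overline\Gamma$ normalizes this discrete group, hence centralizes it, and so is trivial. Thus $\overline\Gamma$ is discrete. By Corollary~\ref{cor:stabilizer}, $\overline\Gamma$ is co-compact in $S/Q$ and $\Gamma\cap Q$ is co-compact in $Q$.

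Since $\Gamma$ is torsion-free, $\tau$ maps $\Gamma\cap Q$ isomorphically onto a lattice in $A_0$. In particular $\Gamma\cap Q\cong\Zb^k$ is central in $\Gamma$. The group $\tau(\Gamma)$ is finitely generated and Abelian, so it has a finite index subgroup of the form $\tau(\Gamma\cap Q)\oplus B$. Put $\Gamma'=\Gamma\cap\tau^{-1}(B)$. Then $(\Gamma\cap Q)\times\Gamma'$ has finite index in $\Gamma$. We identify $\Gamma'$ with its image, a co-compact lattice in $S/Q$.

As $L_0$ is open in $S/Q$, the group $\Gamma_0=\Gamma'\cap L_0$ is a co-compact lattice in $L_0$. By Borel's density theorem its normalizer in $L_0$ is discrete, and so contains $\Gamma_0$ with finite index. This normalizer contains the projection of $\Gamma'$ to $L_0$. Hence $\Gamma_0\times(\Gamma'\cap\prod_{i\geq1}S_i)$ has finite index in $\Gamma'$. By co-compactness, the second factor has finite index in $\prod_{i\geq1}S_i$. Take $\Gamma_i=\Gamma'\cap S_i$.
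\end{proof}

\section{Centralizers and limit sets}\label{sec:centralizers}

In this section $L$ is any connected semisimple Lie group with trivial center and no compact factors.

\begin{theorem}\label{thm:centralizers}
Suppose that $\Gamma\leq L$ is discrete and Zariski dense, with limit set $\Lambda$. If no loxodromic element of $\Gamma$ has virtually cyclic centralizer, then either $\Lambda=\Fc$, or $\Lambda=\Lambda'\times\Lambda''$ for a non-trivial splitting $L=L'\times L''$.
\end{theorem}

Put $\Lambda^{(2)}=(\Lambda\times\Lambda)\cap\Fc^{(2)}$, and let
\[
W_\Lambda=\{w\in W:\Lambda^{(2)}w\subset\Lambda^{(2)}\}.
\]
This is a subgroup of $W$. For $J\subset\Delta$, let $w_J$ be the longest element of the subgroup generated by the reflections in $J$. Let $P_J=L_JU^+\supset P$ and $P_J^-=L_JU^-\supset P^-$ be the parabolic subgroups whose Levi factor $L_J$ has simple roots $J$.

\begin{lemma}\label{lem:cover}
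Under the hypotheses of Theorem~\ref{thm:centralizers}, $\Delta$ is a union of proper subsets $J$ with $w_J\in W_\Lambda$.
\end{lemma}

\begin{proof}
We first recall why $\Gamma$ acts topologically transitively on $\Lambda^{(2)}$. Given non-empty open sets $U\times V$ and $U'\times V'$ in $\Lambda^{(2)}$, choose a loxodromic $\delta\in\Gamma$ with $\delta^+\in U'$ and $\delta^-\in V$. Choose $x\in U$ opposite to $\delta^-$ and $y\in V'$ opposite to $\delta^+$. For large $n$, the pair $(x,\delta^{-n}y)$ lies in $U\times V$, and $\delta^n$ maps it into $U'\times V'$.

For $w\notin W_\Lambda$, the set of pairs in $\Lambda^{(2)}$ that $w$ moves out of $\Lambda^{(2)}$ is non-empty, open and $\Gamma$-invariant. So it is dense. By Theorem~\ref{thm:benoist}, there is a loxodromic $\gamma\in\Gamma$ such that, for all $w\in W$,
\begin{equation}\label{eq:generic}
(\gamma^+,\gamma^-)w\in\Lambda^{(2)}\ \Longrightarrow\ w\in W_\Lambda .
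\end{equation}

Conjugate so that $(\gamma^+,\gamma^-)=(P,w_0P)$. Then $C_\Gamma(\gamma)\leq C_A$ projects with finite kernel onto a discrete subgroup of $\mf a$. By hypothesis, the span $E$ of this subgroup has dimension at least two. It contains the projection $Z$ of $\gamma$, an interior point of $\mf a^+$.

If $E$ meets the interior of $w\mf a^+$, then some element of $C_\Gamma(\gamma)$ projects into that interior. This element is loxodromic with fixed pair $wC_A$. So $w\in W_\Lambda$ by~\eqref{eq:generic}.

Follow a half-circle in $E$ from $Z$ to $-Z$. It passes through the interiors of chambers $v_0\mf a^+,\dots,v_l\mf a^+$, with $v_0=1$, $v_l=w_0$ and all $v_i\in W_\Lambda$. At the point $Y_i$ between the $(i-1)$st and the $i$th chamber, the roots that change sign are exactly those that vanish. Hence $v_{i-1}^{-1}v_i=w_{J_i}$, where $J_i$ is the set of simple roots vanishing on $v_{i-1}^{-1}Y_i$. Since $Y_i\neq0$, the set $J_i$ is proper. Finally $w_0=w_{J_1}\cdots w_{J_l}$, and $w_0$ lies in no proper standard parabolic subgroup of $W$. So the sets $J_i$ cover $\Delta$.
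\end{proof}

\begin{lemma}\label{lem:saturated}
Suppose that $w_J\in W_\Lambda$. Let $J'$ be a connected component of the diagram $J$ that is not a component of $\Delta$. Then $\{g\in L:gP\in\Lambda\}$ is invariant under right multiplication by $P_{J'}$.
\end{lemma}

\begin{proof}
Represent $w_J$ by an element of $L_J$. For $g\in L$ define closed subsets of $L_J$ by
\[
\Theta^+(g)=\{\ell:g\ell w_JP\in\Lambda\},\qquad \Theta^-(g)=\{\ell:g\ell w_0P\in\Lambda\}.
\]
Both are right invariant under $L_J\cap P^-=w_J(L_J\cap P)w_J^{-1}$. Moreover
\begin{equation}\label{eq:theta}
\Theta^\pm(gu\ell)=\ell^{-1}\Theta^\pm(g)\qquad\text{for }u\in U^\pm\text{ and }\ell\in L_J .
\end{equation}

\medskip
\noindent\emph{Step 1: If $\Theta^+(g)$ and $\Theta^-(g)$ are both non-empty, then they are equal.}

Fix $x\in\Lambda\cap gP_J/P$. Let $\ell\in\Theta^-(g)$, and choose $y_n\in\Lambda$ opposite to $x$ with $y_n\to g\ell w_0P$. Write $(x,y_n)=g_nC_A$. Then $g_n\in gP_J$, say $g_n=gu_n\ell_n$ with $u_n\in U^+$ and $\ell_n\in L_J$. Since $w_J\in W_\Lambda$, we have $g_nw_JP\in\Lambda$. That is, $\ell_n\in\Theta^+(g)$.

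The map $(u,\ell)\mapsto u\ell w_0P$ is an open embedding of $U^+\times L_J/(L_J\cap P^-)$ into $\Fc$. So $\ell_n\to\ell$ modulo $L_J\cap P^-$, and $\ell\in\Theta^+(g)$.

For the other inclusion, fix $y\in\Lambda\cap gP_J^-w_0P/P$. Let $\ell\in\Theta^+(g)$, and choose $x_n\in\Lambda$ opposite to $y$ with $x_n\to g\ell w_JP$. Now $(x_n,y)=gu_n\ell_nw_JC_A$ with $u_n\in U^-$ and $\ell_n\in L_J$. Acting by $w_J$ on this pair and taking the second flag gives $\ell_n\in\Theta^-(g)$. As before, $\ell_n\to\ell$ modulo $L_J\cap P^-$, so $\ell\in\Theta^-(g)$.

\medskip
\noindent\emph{Step 2: Symmetries near the identity.}

Fix $x\in\Lambda$ and an opposite flag $y\in\Lambda$. Conjugate so that $(x,y)=(P,w_0P)$. It is enough to show that $P_{J'}/P\subset\Lambda$. By Step 1 we may put $\Theta=\Theta^+(1)=\Theta^-(1)$. Let
\[
\Uc^+=\{u\in U^+:\Theta^-(u)\neq\emptyset\},\qquad \Uc^-=\{v\in U^-:\Theta^+(v)\neq\emptyset\}.
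\]
These are the projections of $\Lambda$ to $L/P_J^-$ and $L/P_J$, read in the affine charts $U^+$ and $U^-$. So every neighborhood of $1$ in $\Uc^\pm$ is Zariski dense in $U^\pm$. By Step 1 and~\eqref{eq:theta},
\[
\Theta^-(u)=\Theta^+(u)=\Theta\quad(u\in\Uc^+),\qquad \Theta^+(v)=\Theta^-(v)=\Theta\quad(v\in\Uc^-).
\]

On a Zariski open neighborhood of $(1,1)$ in $U^+\times U^-$ there is a unique factorization
\[
u^{-1}v=v'\,b(u,v)\,u',\qquad v'\in U^-,\quad b(u,v)\in L_J,\quad u'\in U^+ .
\]
The map $b$ is rational, commutes with conjugation by $L_J$, and satisfies $b(1,1)=1$. Suppose that $(u,v)\in\Uc^+\times\Uc^-$ lies in its domain. Apply~\eqref{eq:theta} to the two expressions
\[
g=uv'=v\,(u')^{-1}\,b(u,v)^{-1}.
\]
We get $\Theta^-(g)=\Theta$ and $\Theta^+(g)=b(u,v)\Theta$. By Step 1, $b(u,v)\Theta=\Theta$.

\medskip
\noindent\emph{Step 3: The stabilizer of $\Theta$.}

Let $B$ be the identity component of the closed group $\{\ell\in L_J:\ell\Theta=\Theta\}$. Let $\mf b$ be its Lie algebra, and let $\widehat{\mf b}$ be the Lie algebra of its Zariski closure. By Step 2, $b(u,v)\in B$ for all $(u,v)\in\Uc^+\times\Uc^-$ close enough to $(1,1)$. By Zariski density, every value of $b$ lies in the Zariski closure of $B$.

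Choose $\beta\in\Delta\setminus J$ adjacent to $J'$. Choose an $\mf{sl}_2$-triple $(Y^+,H_\beta,Y^-)$ with $Y^\pm$ in the root spaces of $\pm\beta$ and $H_\beta\in\mf a$. A computation in $\SL_2(\Rb)$ gives
\[
b(\exp sY^+,\exp tY^-)=\exp\big(\log(1-st)\,H_\beta\big)
\]
for small $s,t$. The set of values of $b$ is invariant under conjugation by $L_J$. So $\widehat{\mf b}$ contains the ideal of $\mf l_J$ generated by $H_\beta$.

Let $\mf s$ be the non-compact simple ideal of $\mf l_J$ with simple roots $J'$. Some root in $J'$ is non-zero on $H_\beta$, so $\mf s\subset\widehat{\mf b}$. A linear Lie algebra and its algebraic hull have the same derived algebra~\cite[\S7]{Bor}. Hence $\mf s=[\mf s,\mf s]\subset\mf b$.

So $\Theta$ is invariant under the connected subgroup with Lie algebra $\mf s$. This subgroup acts transitively on $P_{J'}/P$, and $w_J^{-1}\in\Theta$. Thus $P_{J'}/P\subset\Lambda$.
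\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centralizers}]
Consider the sets $J$ given by Lemma~\ref{lem:cover}. Suppose that none of them contains a component of $\Delta$. By Lemma~\ref{lem:saturated}, the preimage of $\Lambda$ in $L$ is right invariant under $P_{\{\alpha\}}$ for every $\alpha\in\Delta$. These groups generate $L$, so $\Lambda=\Fc$.

Otherwise some $J$ contains a component of $\Delta$. Let $I$ be the union of all components of $\Delta$ contained in this $J$. Then $I$ and $\Delta\setminus I$ define a non-trivial splitting $L=L'\times L''$. Write flags as $x=(x',x'')$ accordingly.

If $(x,y)=gC_A\in\Lambda^{(2)}$, then $gw_Iw_{J\setminus I}P\in\Lambda$. Lemma~\ref{lem:saturated} applies to each component of $J\setminus I$, so $gw_IP=(y',x'')\in\Lambda$. Since $\Lambda^{(2)}$ is dense in $\Lambda\times\Lambda$, we have $(y',x'')\in\Lambda$ for all $x,y\in\Lambda$. Thus $\Lambda$ is a product.
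\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We return to the notation of Section~\ref{sec:split}, and replace $\Gamma$ by the subgroup in Proposition~\ref{prop:split}. If $r=0$, then $S=L$, and assertion (3) follows from Corollary~\ref{cor:stabilizer}.

Fix $i\geq1$. The group $\Gamma_i$ is discrete and Zariski dense in $L_i$, with limit set $\Lambda_i$. In particular it is not virtually cyclic. By Theorem~\ref{thm:centralizers}, it contains a loxodromic element $\gamma$ with virtually cyclic centralizer. It remains to show that $\gamma$ is Morse in $\Gamma_i$.

Write $\Gamma=\Gamma_i\times\Gamma^i$ and $X_L=X_i\times X^i$, where $X_i$ is the symmetric space of $L_i$. Let $o=(o_i,o^i)$. Give $\Gamma_i$ a word metric.

\begin{lemma}\label{lem:retraction}
There is a coarsely Lipschitz map $\rho:X_i\to\Gamma_i$ such that:
\begin{enumerate}[(a)]
\item $d(\rho(\delta x),\delta\rho(x))$ is bounded over all $\delta\in\Gamma_i$ and $x\in X_i$, and
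\item $\rho(x_n)\to\infty$ whenever $x_n$ converges to a point of $|\Lambda_i|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an equivariant quasi-isometry $M\to\Gamma$. Compose it with $\pi$ and with the projection to $\Gamma_i$. The resulting map $X_L\to\Gamma_i$ is coarsely Lipschitz, $\Gamma_i$-equivariant and $\Gamma^i$-invariant. Let $\rho$ be its restriction to $X_i\times\{o^i\}$.

The group $\Gamma_i$ acts on $X^i$ only by translations of the Euclidean factor, on which $\Zb^k\leq\Gamma^i$ acts co-compactly. So $\delta o^i$ is at uniformly bounded distance from $\Gamma^io^i$. This proves (a).

Suppose that $x_n\to\xi\in|\Lambda_i|$ and that $\rho(x_n)$ is bounded. Then there are $\delta_n\in\Gamma^i$ such that $\pi(x_n,\delta_no^i)$ is bounded. Along a subsequence, $(x_n,\delta_no^i)$ converges to some $\zeta\in\Oc$.

If $\delta_no^i$ is bounded, then $\zeta=\xi\in|\Lambda|$. Otherwise we may assume that $\delta_no^i\to\eta\in\partial X^i$. Then $\eta\in|\Lambda|$ by Observation~\ref{obs:flags}(a), and $\zeta$ lies on the arc from $\xi$ to $\eta$ in the join $\partial X_i*\partial X^i$. Since $\Lambda_i$ is a direct factor of $\Lambda$, there is a flag $x\in\Lambda$ such that $c(x)$ contains both $\xi$ and $\eta$, and hence the arc. So again $\zeta\in|\Lambda|$. This contradicts Corollary~\ref{cor:stabilizer}. Applying the argument to subsequences proves (b).
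\end{proof}

By (a), the orbit map $\Gamma_i\to X_i$ is a quasi-isometric embedding.

Let $F\subset X_i$ be the maximal flat determined by $(\gamma^+,\gamma^-)$, and fix $z\in F$. The element $\gamma$ acts on $F$ by a translation. Put $\xi^\pm=\lim_{n\to\infty}\gamma^{\pm n}z$. For $x\in F$, the elements $\rho(x)^{-1}\gamma\rho(x)$ form a bounded set. So $\rho(F)$ lies in finitely many right cosets of the centralizer of $\gamma$, and therefore
\begin{equation}\label{eq:line}
\rho(F)\text{ lies within bounded distance of }\gamma^{\Zb}.
\end{equation}

\begin{lemma}\label{lem:nopath}
No continuous path in $\partial F\cap|\Lambda_i|$ joins $\xi^-$ to $\xi^+$.
\end{lemma}

\begin{proof}
Suppose that $\eta:[0,1]\to\partial F\cap|\Lambda_i|$ is such a path. Let $\eta_n(s)\in F$ be the point at distance $d(z,\gamma^nz)$ along the ray from $z$ to $\eta(s)$. Then $\eta_n$ joins $\gamma^{-n}z$ to $\gamma^nz$.

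Subdivide $\eta_n$ into steps of size at most one, apply $\rho$, and use~\eqref{eq:line}. This gives a sequence of powers of $\gamma$ from $\gamma^{-n}$ to $\gamma^n$. It stays uniformly close to $\rho\circ\eta_n$, and consecutive exponents differ by an amount bounded independently of $n$. So there are $s_n\in[0,1]$ for which $\rho(\eta_n(s_n))$ is bounded. A subsequence of $\eta_n(s_n)$ converges to a point of $|\Lambda_i|$. This contradicts Lemma~\ref{lem:retraction}(b).
\end{proof}

\begin{lemma}
The element $\gamma$ is Morse in $\Gamma_i$.
\end{lemma}

\begin{proof}
Suppose not. Transfer the paths of Theorem~\ref{thm:detour} to $X_i$. For some $C\geq1$ and infinitely many $n$, we obtain a $Cn$-Lipschitz path $\eta_n:[0,1]\to X_i$ from $\gamma^{-n}z$ to $\gamma^nz$. It stays within $C$ of $\Gamma_iz$ and outside the ball of radius $n/C$ about $z$.

For $t\leq n/C$, let $\eta_n(s,t)$ be the point at distance $t$ from $z$ on the segment $[z,\eta_n(s)]$. Projection to a ball is $1$-Lipschitz and the metric is convex, so
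\[
d(\eta_n(s,t),\eta_n(s',t))\leq C^2t\,|s-s'| .
\]
By the Arzel\`a--Ascoli theorem, a subsequence of $\eta_n$ converges to a path $\eta$ in $\partial X_i$ from $\xi^-$ to $\xi^+$. It lies in $|\Lambda_i|$ by Observation~\ref{obs:flags}(a). In terms of the angular metric it satisfies
\begin{equation}\label{eq:angle}
2\sin\big(\tfrac12\angle(\eta(s),\eta(s'))\big)\leq C^2|s-s'| .
\end{equation}

By Observation~\ref{obs:flags}(b), the limit $\eta_\infty(s)=\lim_{n\to\infty}\gamma^n\eta(s)$ exists and lies in $\partial F\cap|\Lambda_i|$. The angular metric is invariant under isometries and is lower semicontinuous~\cite[Chapter II.9]{BH}. So $\eta_\infty$ also satisfies~\eqref{eq:angle}, and is continuous. It joins $\xi^-$ to $\xi^+$, which contradicts Lemma~\ref{lem:nopath}.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:trichotomy}]
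If $\Gamma$ is not virtually a product of two infinite groups, then the decomposition consists of a single factor $\Zb$, $\Gamma_1$ or $\Gamma_0$. In the first two cases $\Gamma$ has a Morse element. In the last case $Q$ is compact and $\Gamma$ is an irreducible co-compact lattice in its Zariski closure. If the real rank is one, then $\Gamma$ is hyperbolic and again has a Morse element.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Here $k=0$ and $\overline L$ is simple. So $\Gamma$ is virtually $\Gamma_1$, or is a co-compact lattice in $G$. In the second case the virtual cohomological dimension of $\Gamma$ equals both $\dim X$ and $\dim M$. This forces $H$ to be compact.
\end{proof}

\section{Proof of Theorem~\ref{thm:hpq}}\label{sec:hpq}

Let $V=\Rb^{p,q+1}$, and let $\Gamma$ and $M\subset\Hb^{p,q}$ be as in the theorem. Now $X$ is the space of negative definite $(q+1)$-planes $E\subset V$, and $X_m=\{E:m\in E\}$. So $\pi(E)$ is the unique point of $M\cap E$. We keep the group $L$ from Section~\ref{sec:avoid}.

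\subsection{The boundary cone}
The next facts are standard; compare~\cite{BK,SST}. For $E\in X$, the orthogonal projection $M\to E^\perp$ does not decrease lengths. As $M$ is complete, this projection is a diffeomorphism. So $M$ is the graph of a $1$-Lipschitz map $E^\perp\to E$. It follows that $\ip{m-m',m-m'}\geq0$, that is,
\begin{equation}\label{eq:acausal}
\ip{m,m'}\leq-1\qquad\text{for all }m,m'\in M .
\end{equation}

Let $\Sigma$ be the set of non-zero limits of sequences $t_nm_n$, with $m_n\in M$ and $t_n\to0^+$. It consists of null vectors, and $\partial M$ is its set of rays. By the graph description, $\Sigma$ projects onto $E^\perp\setminus\{0\}$ for every $E\in X$. Put
\[
\Cc=\{v\in V:\ip{v,x}\leq0\text{ for all }x\in\Sigma\},\qquad V'=\Span\Sigma .
\]

\begin{lemma}\label{lem:cone}\
\begin{enumerate}[(a)]
\item $\ip{m,x}<0$ for all $m\in M$ and $x\in\Sigma$. So $M$ lies in the interior of $\Cc$.
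\item $\Sigma$ is the set of non-zero null vectors in $\Cc$.
\item $(V')^\perp$ is negative definite.
\item Suppose that $g_n\in\OO(V)$ preserve $\Cc$, that $\|g_n\|\to\infty$, and that $g_n/\|g_n\|\to T$. Then $T$ maps the interior of $\Cc$ into $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By~\eqref{eq:acausal}, $\ip{\cdot,x}\leq0$ on $M$. If it vanished at $m$, then $x$ would be orthogonal to $T_mM$. But $(T_mM)^\perp$ is negative definite and $x$ is null.

(b) By~\eqref{eq:acausal}, $\Sigma\subset\Cc$. Conversely, let $u+e\in E^\perp\oplus E$ be a non-zero null vector of $\Cc$. Choose $u+e'\in\Sigma$. For the Euclidean structures on $E^\perp$ and $E$ we have $|e|=|e'|=|u|$ and $|u|^2-e\cdot e'\leq0$. Hence $e=e'$.

(c) If $v\in(V')^\perp$ were non-zero and null, then both $v$ and $-v$ would lie in $\Sigma$ by (b), contrary to (a). If $\ip{v,v}>0$, choose $E\subset v^\perp$. Some $x\in\Sigma$ projects to $v$ in $E^\perp$, and then $\ip{x,v}>0$. So $v\notin(V')^\perp$.

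(d) The image of $T$ is totally isotropic and $T(\Cc)\subset\Cc$. So $T(\Cc)\subset\Sigma\cup\{0\}$. If $T$ killed an interior point of $\Cc$, then $T(\Cc)$ would be the whole image of $T$. By (a), the set $\Sigma\cup\{0\}$ contains no line.
\end{proof}

By (a), the convex cone $\conv\Sigma$ has a compact base. So it is generated by its \emph{extreme vectors}, meaning the vectors on its extreme rays. These lie in $\Sigma$.

Write $V_\chi$ for the weight spaces of $\mf a$ in $V$. Then $V_\chi\perp V_\nu$ unless $\chi+\nu=0$. By (c), $\mf a$ acts trivially on $(V')^\perp$, and so faithfully on $V'$.

\begin{lemma}\label{lem:extreme}
If $x$ is an extreme vector, then $\Rb x=gV_\chi$ for some $g\in L$ and some one-dimensional $P$-invariant weight space $V_\chi$.
\end{lemma}

\begin{proof}
By co-compactness and Lemma~\ref{lem:cone}(d), $x$ is a positive multiple of $Tm$, where $m\in M$ and $T=\lim\gamma_n/\|\gamma_n\|$ with $\gamma_n\in\Gamma\cap L$. For small $v\in V$, both $Tm\pm Tv$ lie in $\Sigma$. Since $x$ is extreme, the image of $T$ is $\Rb x$.

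The Cartan decomposition gives $T=gT_0g'$ with $g,g'\in L$ and $T_0=\lim a_n/\|a_n\|$, where $a_n\in\exp\mf a^+$. The map $T_0$ is scalar on each weight space, so its image is a one-dimensional weight space $V_\chi$. If $\chi+\alpha$ were a weight for some positive root $\alpha$, then $T_0$ would be non-zero on $V_{\chi+\alpha}$ too. So $V_\chi$ is $P$-invariant.
\end{proof}

\subsection{The rank one case}

\begin{lemma}\label{lem:rankone}
If $\gamma\in\Gamma\cap L$ is loxodromic, has infinite order, and has virtually cyclic centralizer in $\Gamma$, then $\gamma$ has rank one.
\end{lemma}

\begin{proof}
After conjugating in $L$, write $\gamma=k\exp Z$ with $Z\neq0$ in the interior of $\mf a^+$ and $k$ in the compact part of $C_A$. Let $\mathcal Z$ be the set of one-dimensional weight spaces that meet $\Sigma$.

Let $z$ be an extreme vector. Let $z_+$ and $z_-$ be its non-zero components for the largest and the smallest eigenvalue of $Z$ that occur in $z$. Apply Lemma~\ref{lem:extreme} and the Bruhat decompositions $L=N^-WP=N^+WP$. These show that each of $z_\pm$ spans a one-dimensional weight space. Also $\gamma^{\pm n}\Rb z\to\Rb z_\pm$, so $\Rb z_\pm\in\mathcal Z$.

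Let $\lambda>0$ be the largest eigenvalue of $Z$. The extreme vectors span the non-degenerate space $V'$. So some $z_+$ has eigenvalue $\lambda$; let $x\in\Sigma$ span its line. Some extreme vector $z$ is not orthogonal to $x$. For this $z$, the vector $z_-$ has eigenvalue $-\lambda$; let $y\in\Sigma$ span its line. Then $\ip{x,y}\neq0$, so $x$ and $y$ have opposite weights $\pm\chi$.

We claim that $\mathcal Z=\{\Rb x,\Rb y\}$. Suppose that $v\in\Sigma$ spans a weight space $V_\nu$ with $\nu\neq\pm\chi$. Since $v$ is null, $\nu\neq0$. Let $a_t\in\OO(V)$ act by $e^{\pm t}$ on $V_{\pm\nu}$ and trivially on the other weight spaces. It commutes with $\gamma$. So Lemma~\ref{lem:centralizer} gives
\[
\pi(a_to)=\gamma^{n_t}m_t ,
\]
with $n_t\in\Zb$ and $m_t$ in a compact subset of $M$. The vectors $a_t^{-1}\gamma^{n_t}m_t$ are unit vectors in the definite plane $o$, so they are bounded. Their products with $x$, $y$ and $v$ are
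\[
e^{-n_t\lambda}\ip{m_t,x},\qquad e^{n_t\lambda}\ip{m_t,y},\qquad e^{t-n_t\nu(Z)}\ip{m_t,v}.
\]
By Lemma~\ref{lem:cone}(a), the three products involving $m_t$ are bounded away from zero. The first two expressions force $n_t$ to be bounded. The third is then unbounded as $t\to+\infty$. This contradiction proves the claim.

So every extreme vector $z$ outside $\Rb x\cup\Rb y$ has $z_+\in\Rb x$ and $z_-\in\Rb y$. Such a $z$ is orthogonal to neither $x$ nor $y$. It follows that the $\pm\lambda$ eigenspaces of $Z$ are $\Rb x$ and $\Rb y$, so $\gamma^{\pm1}$ are proximal. All products of vectors in $\Sigma$ are non-positive, so also
\[
x^\perp\cap\conv\Sigma=\Rb_{>0}\,x,\qquad y^\perp\cap\conv\Sigma=\Rb_{>0}\,y .\qedhere
\]
\end{proof}

We pass to acylindrical hyperbolicity through the following result.

\begin{theorem}[{Islam~\cite[Theorem 1.4]{Isl}}]\label{thm:islam}
Let $\Gamma$ be a discrete group of automorphisms of a properly convex domain $\Omega$. Suppose that some element of $\Gamma$ translates along a segment $(a,b)\subset\Omega$ with $a,b\in\partial\Omega$, and that no $z\in\partial\Omega$ satisfies $[a,z]\cup[z,b]\subset\partial\Omega$. Then $\Gamma$ is virtually cyclic or acylindrically hyperbolic.
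\end{theorem}

\begin{lemma}\label{lem:acyl}
If $\Gamma$ contains a rank one element $\gamma$, then $\Gamma$ is acylindrically hyperbolic.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cone}(c), the map $\Gamma\to\PGL(V')$ has finite kernel and discrete image. The interior $\Omega_1$ of $\Pb(\Cc\cap V')$ is an invariant properly convex domain. Let $x,y\in\Sigma$ span the attracting and repelling lines $a,b$ of $\gamma$. No vector of $\Sigma$ is orthogonal to both, so $(a,b)\subset\Omega_1$.

Let $\Omega$ be the open $1$-neighborhood of $\Pb(\conv\Sigma)\cap\Omega_1$ in the Hilbert metric of $\Omega_1$. Hilbert neighborhoods of convex sets are convex~\cite{CLT}. So $\Omega$ is an invariant properly convex domain containing $(a,b)$.

A point $z\in\overline\Omega\cap\Pb(x^\perp)$ lies in $\partial\Omega_1$. By the definition of $\Omega$, it lies in the same open face of $\Omega_1$ as a point of $\Pb(\conv\Sigma)$. That point is also in $\Pb(x^\perp)$, so it is $a$. The attracting point of a proximal automorphism is extreme~\cite[Section 2]{Zim}. Hence $z=a$.

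Now suppose that $[a,z]\subset\partial\Omega$ with $z\neq a$. Then $z\notin\Pb(x^\perp)$, so $\gamma^{-n}z\to b$. This gives $[a,b]\subset\partial\Omega$, a contradiction. So Theorem~\ref{thm:islam} applies. Since $p\geq2$, the group $\Gamma$ is not virtually cyclic.
\end{proof}

\subsection{The higher rank case}

\begin{lemma}\label{lem:lattice}
If alternative (3) of Corollary~\ref{cor:trichotomy} holds, then so do conditions (1) and (2) of Theorem~\ref{thm:hpq}.
\end{lemma}

\begin{proof}
Here $\Lambda=\Fc$. By Lemma~\ref{lem:extreme}, $\Gamma\cap L$ acts minimally on the $L$-orbit of the line through any extreme vector. Since $L$ is connected, it maps extreme vectors into $\Sigma$. So $L$ preserves $\conv\Sigma$, and hence $\Cc$ and $\Sigma$.

Let $E$ be the plane corresponding to $o$, and let $K_L=K\cap L$. Average $\pi(E)$ over $K_L$ and rescale. This gives a $K_L$-fixed point $v\in E\cap\Hb^{p,q}$ in the interior of $\Cc$. By Lemma~\ref{lem:cone}(d), the orbit map $g\mapsto gv$ is proper on $L$. So the stabilizer of $v$ is $K_L$, and $M'=L\cdot v$ is an embedded copy of $X_L$. Its dimension is the virtual cohomological dimension of $\Gamma$, which is $p$.

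Elements of $\mf p$ map $E$ into $E^\perp$, so $T_vM'=E^\perp$. Thus $M'$ is spacelike. The map equal to $+1$ on $E$ and to $-1$ on $E^\perp$ fixes $v$ and acts on $L$ by inverse transposition. So it preserves $M'$. By homogeneity $M'$ is extrinsically symmetric, and its rank is $\dim\mf a\geq2$.

The boundary cone $\Sigma'$ of $M'$ consists of null vectors in $\Cc$, so $\Sigma'\subset\Sigma$. Lemma~\ref{lem:cone}(b), applied to $M'$, then gives $\Sigma\subset\Sigma'$. This proves (1).

Each $x\in\Sigma$ is a sum of extreme vectors. It is orthogonal to all of them, since $\ip{x,x}=0$ and all products are non-positive. So for (2) it is enough to join any two extreme vectors by at most two photon segments.

By Lemma~\ref{lem:extreme} and the Bruhat decomposition, after applying an element of $L$ both vectors span weight spaces. They are orthogonal unless their weights are opposite, say $\pm\chi$. The weights $\nu$ for which $V_\nu$ meets $\Sigma$ form a $W$-invariant set. By Lemma~\ref{lem:extreme}, its convex hull contains every weight of $V'$. So this set spans $\mf a^*$, and contains some $\nu\neq\pm\chi$. A vector in $V_\nu\cap\Sigma$ is orthogonal to both given vectors.
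\end{proof}

\subsection{The equivalences}
Corollary~\ref{cor:trichotomy} and Lemma~\ref{lem:lattice} give $(6)\Rightarrow(1)$ and $(6)\Rightarrow(2)$. The implication $(1)\Rightarrow(6)$ holds because every geodesic of $M'$ lies in a flat plane. The implications $(2)\Rightarrow(3)\Rightarrow(4)$ are immediate.

For $(4)\Rightarrow(6)$, suppose that $\Gamma$ has a Morse element. Then $\Gamma$ is not a higher rank co-compact lattice. It is also neither virtually cyclic nor virtually a product. So its decomposition consists of a single factor, which is $\Gamma_1$ or a lattice $\Gamma_0$ of real rank one. In both cases $\Gamma$ contains a loxodromic element of infinite order with virtually cyclic centralizer; for $\Gamma_1$ this is Theorem~\ref{thm:centralizers}. By Lemma~\ref{lem:rankone}, this element has rank one.

Finally, Lemma~\ref{lem:acyl} gives $(5)\Rightarrow(4)$. Every finitely generated acylindrically hyperbolic group contains a Morse element~\cite{Sis}, which gives $(6)\Rightarrow(5)$. \qed

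\end{document}
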